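# The Inextensible Conga Line and Curve Shortening Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** A random walk in $\mathbb R^d$, $d\ge2$, drags a line of particles tied together by strings of unit length. We prove that the paths of the particles have a universal scaling limit: the curve shortening flow of a Brownian path, continued through its singularities. We deduce that the $k$-th particle has long-run speed asymptotic to $\lambda_d/\sqrt k$, and that asymptotically $(3\lambda_dn/2)^{2/3}$ particles have moved after $n$ steps. The constant $\lambda_d$ depends only on the dimension.

## 1. Introduction

In a Conga line, each dancer is pulled along by the one in front. Followers cut corners, so the leader's path is smoothed as it passes down the line. Banerjee [2] introduced a model in which the leader performs a Gaussian random walk and, at every step, each follower covers a fixed fraction of the distance to its predecessor. This rule is linear. The particle paths are close to the heat flow of a Brownian path, and the number of particles in appreciable motion grows linearly in time. Banerjee pointed to the curve shortening problem as a close relative of his model.

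In this article we give the dancers arms of fixed length. The model becomes nonlinear, the growth exponent changes, and curve shortening flow becomes the exact scaling limit.

Fix $d\ge2$. Let $Z_1,Z_2,\dots$ be i.i.d. vectors in $\mathbb R^d$ with mean zero, identity covariance and a finite moment of some order greater than two. The leader $X_0(t)$ is the linear interpolation of their partial sums. The particles $X_1,X_2,\dots$ start at the origin and obey
$$|X_{k-1}-X_k|\le1,\qquad dX_k=(X_{k-1}-X_k)\,ds_k, \tag{1.1}$$
where $s_k$ is continuous, nondecreasing, and increases only when $|X_{k-1}-X_k|=1$. Thus a particle moves only when its string is taut, and $s_k(t)$ is the distance it has travelled. Each stage is a sweeping process with a unique Lipschitz solution [12]. Let $K_n$ be the number of followers that have moved by time $n$.

We answer three questions, which parallel those studied in [2].

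1. *What do the particle paths look like?* Under diffusive scaling, the path of particle $k$ is the curve shortening flow of a Brownian path at time $k/2$ (Theorem 2).
2. *How long are they?* The flow of a Brownian path of unit duration has length asymptotic to $\lambda_d/\sqrt{2t}$ as $t\to0$, with $0<\lambda_d<\infty$. Particle $k$ moves at long-run speed asymptotic to $\lambda_d/\sqrt k$ (Theorems 3 and 4).
3. *Where does the frozen tail begin, and what is the shape of the line?* By Theorem 4, in probability,
$$\frac{K_n}{n^{2/3}}\to\Big(\frac{3\lambda_d}2\Big)^{2/3},\qquad \frac1{\sqrt n}\sup_k\Big|X_k(n)-X_0\Big(\big(n-\tfrac{2}{3\lambda_d}k^{3/2}\big)_+\Big)\Big|\to0 .$$

The restriction $d\ge2$ is necessary. For $d=1$, $K_n$ is within one of $\max_{[0,n]}|X_0|$.

In Section 2 we represent each particle as an average of past positions of the leader. Unlike in [2], the weights depend on the path. They are totally positive in the sense of Karlin [9], and this gives a bound on length in the spirit of Lauer's estimate for plane curves [10]. The representation is a discrete relative of that of Soner and Touzi [14].

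In Section 3 we prove that iterated following approximates curve shortening flow for every rectifiable curve, in every codimension and past all singular times (Theorem 1). Repeated pursuit and repeated tractrices were known to straighten curves in the long run [3, 11]; Theorem 1 identifies the evolution. Our definition of the flow and its contraction of area are due to Altschuler and Grayson [1]. We use the contraction in the form developed in [15]; see also [13].

In Section 4 we pass to Brownian motion. The area between a Brownian path and its approximations does not tend to zero, so contraction alone is insufficient. We use in addition that a small loop has little effect on the flow, however much area it encloses.

In Section 5 we obtain sharp asymptotics for length, and in Section 6 we deduce the growth law. The main difficulty there is that a long, nearly retraced excursion has large length but little area.

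**Notation.**

(i) An *arc* is a continuous map from a compact interval to $\mathbb R^d$. We write $\operatorname{len}\gamma$ for its length, $\gamma[u,v]$ for a restriction, $\gamma\cdot\beta$ for concatenation and $[p,q]$ for a segment. The Fréchet distance is the uniform distance modulo reparametrization.

(ii) $M(\gamma,r)$ is the least number of subarcs of diameter at most $r$ into which $\gamma$ can be cut.

(iii) $\mathbb P,\mathbb E,O_P,o_P$ refer to the walk. $\mathbf P,\mathbf E$ refer to auxiliary randomness, with the walk fixed. The constants $c,C$ depend at most on $d$ and the step law.

## 2. The discrete Conga line

### 2.1 One string

Let $x:[0,T]\to\mathbb R^d$ be Lipschitz. Let $y$ be its follower as in (1.1), with $y(0)=x(0)$ and distance travelled $s$, and put $z=x-y$. Since $\langle z,\dot z\rangle=0$ almost everywhere on $\{|z|=1\}$,
$$|\dot x|^2=\dot s^2+|\dot z|^2,\qquad \dot s=\langle\dot x,z\rangle\ \text{ where }\dot s>0. \tag{2.1}$$

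Define $Px$ to be $y$ followed by the segment $[y(T),x(T)]$, traversed at constant speed during $[T,T+1]$. It has the same ends as $x$ and lies within Fréchet distance one of $x$. We extend $s$ to $[0,T+1]$ as the arclength of $Px$.

The arc $P^k(X_0[0,n])$ is the whole path of particle $k$ when the leader stops at time $n$ and reels the line in. Up to time $n$ it coincides with $X_k$.

Put $s^{-1}(v)=\inf\{t\ge0:s(t)\ge v\}$. Let $Y$ be the unit speed parametrization of $Px$ and $Y'$ its left derivative. Then
$$x(s^{-1}(v))=Y(v)+Y'(v),\qquad 0<v\le s(T). \tag{2.2}$$

**Lemma 1.** *Let $x$ have unit speed and let $D=\operatorname{len}x-\operatorname{len}Px$. Then $\int_0^T|\dot x-z|^2ds\le2D$, and there is a measure $\mathfrak m$ of mass at most $D$ such that*
$$|Y'(w)-Y'(v)|^2\le4(1+w-v)\,\mathfrak m[v,w],\qquad 0<v<w.$$

**Proof.** We may assume $s(T)>0$. If $t_0\ge1$ is the first time at which $|z|=1$, then
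$$D=(t_0-1)+\int_{t_0}^T(1-\dot s)\,dt+(1-|z(T)|).$$
The first claim follows from $|\dot x-z|^2\dot s=2(1-\dot s)\dot s$.

For $t_0\le t<t'\le T$, put $m=\int_t^{t'}(1-\dot s)$ and $h=s(t')-s(t)$. By (2.1) and Cauchy–Schwarz,
$$|z(t')-z(t)|^2\le\min\{4,m(m+2h)\}\le2(1+h)m.$$
Take $\mathfrak m$ to be the image under $s$ of $(1-\dot s)\,dt$ on $[t_0,T]$. Add an atom of mass $1-|z(T)|$ at $s(T)$ to account for the final segment. ∎

### 2.2 A martingale representation

Put $b(t)=e^{s(t)}$ for $t\le T$ and $b(T+\alpha)=b(T)/(1-\alpha)$ for $0\le\alpha\le1$. Put $\chi(w)=s^{-1}(\log w)$ for $w\le b(T)$ and $\chi(w)=T$ otherwise. Given $t$ and a standard exponential variable $E$, define
$$U=\chi\big(b(t)e^{-E}\big)\le t.$$

**Lemma 2.** *We have*
$$\mathbf E\,x(U)=Px(t),\qquad \mathbf E|x(U)-Px(t)|^2\ge\mathbf P(0<U<T).$$
*If $t\le T$, then $s(U)=(s(t)-E)_+$. For every $t$, either $U=T$ or $s(t)-s(U)\le E$.*

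**Proof.** On $[0,T]$ we have $dy=(x-y)\,ds$ and $d|y|^2=(|x|^2-|y|^2-1)\,ds$. Integrating with the factor $e^s$ gives
$$y(t)=\mathbf Ex(U),\qquad |y(t)|^2=\mathbf E|x(U)|^2-\mathbf P(U>0).$$
For $t=T+\alpha$, the law of $U$ is $(1-\alpha)$ times its law for $t=T$, plus $\alpha\delta_T$. This gives the first two claims. The others follow from the definition and $\log b(t)\ge s(t)$. ∎

Write $X_j=P^jx$, extended as a constant after time $T+j$. Starting from $U_k=t\le T+k$, apply the construction with independent exponentials $E_k,\dots,E_1$. This gives the *backward chain* $U_k\ge\dots\ge U_0$. We write $\mu_{k,t}$ for the law of $U_0$. It is continuous in total variation and stochastically increasing as a function of $t$, and stochastically decreasing in $k$.

As $j$ decreases, $X_j(U_j)$ is a martingale with increments bounded by $2+E_j$. The endpoints $0$ and $T+j$ are absorbing. Hence Lemma 2 and Burkholder's inequality give
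$$\mathbf E|x(U_0)-X_k(t)|^2\ge k\,\mu_{k,t}(0,T),\qquad \mathbf E|x(U_0)-X_k(t)|^4\le Ck^2. \tag{2.3}$$

### 2.3 An upper bound on length

**Lemma 3.** *Partition $[0,T]$ into cells: $\{0\}$, $\{T\}$, and finitely many intervals on each of which $x$ has diameter at most $\sqrt k$. Number the cells from left to right, and let $\Lambda(u)$ be the number of the cell containing $u$. Then*
$$ds_k(t)\le C\sqrt k\;d_t\!\int\Lambda\,d\mu_{k,t}.$$
*In particular, $\operatorname{len}P^kx\le C\sqrt k\,M(x,\sqrt k)$.*

**Proof.** Call a signed measure *ordered* if it is nonpositive to the left of some point and nonnegative to the right. Images under nondecreasing maps preserve this property. So does replacing $\nu$ by $\int\mathrm{Unif}[0,b]\,\nu(db)$, whose density at $w$ is $\int_{b\ge w}b^{-1}\nu(db)$; an atom at infinity stays there. Each step of the chain is composed of such operations.

Thus $\mu_{k,t'}-a\mu_{k,t}$ is ordered for all $t<t'$ and $a>0$. Consequently $\mu_{k,t'}-\mu_{k,t}=g\bar\mu$, where $\bar\mu$ is the average of the two measures and $g$ is nondecreasing.

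If an interior cell had $\mu_{k,t}$-mass at least $1-c$, then (2.3) would give
$$(1-c)k\le\operatorname{Var}x(U_0)\le k/2+Ck\sqrt c.$$
This is false for small $c$. So interior cells have $\bar\mu$-mass at most $1-c$.

Let $U,U'$ be independent with law $\bar\mu$, and write $\Delta f=f(U)-f(U')$. If $U,U'$ lie in the same interior cell, compare both with a third sample lying outside that cell. Pairs in the same endpoint cell have $\Delta g=0$. The triangle inequality therefore gives
$$\mathbf E|\Delta g|\le(1+2/c)\,\mathbf E|\Delta g||\Delta\Lambda|.$$
Since $|\Delta x|\le\sqrt k(1+|\Delta\Lambda|)$ and both $g$ and $\Lambda$ are nondecreasing,
$$|X_k(t')-X_k(t)|=\tfrac12|\mathbf E\,\Delta g\,\Delta x|\le C\sqrt k\,\mathbf E\,\Delta g\,\Delta\Lambda=2C\sqrt k\int\Lambda\,d(\mu_{k,t'}-\mu_{k,t}).\qquad∎$$

For the walk we have
$$\mathbb E\,M(X_0[0,k],\sqrt k)^2\le C. \tag{2.4}$$
Indeed, stop the walk at the successive integer times at which it has moved more than $\sqrt k/2$ since the last stop. By Kolmogorov's inequality, each gap exceeds $ck$ with probability at least $1/2$. The number of stops before time $k$ thus has a geometric tail. Each stop accounts for two subarcs. A step $Z$ requires at most $k^{-1/2}|Z|\mathbf 1_{|Z|>\sqrt k}$ further ones, a variable whose first two moments are at most $d/k$.

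Write $L_k=\operatorname{len}P^k(X_0[0,n])$ and $D_k=L_{k-1}-L_k$. Then $\mathbb EL_0\le Cn$ and
$$\mathbb EL_k\le C(n/\sqrt k+\sqrt k). \tag{2.5}$$

## 3. Approximation by curve shortening flow

### 3.1 The flow through singularities

For rectifiable arcs with the same ends, let $\mathcal A(\gamma,\beta)$ be the infimum of the areas, counted with multiplicity, of Lipschitz homotopies between them that fix the ends. This pseudometric ignores parametrization and backtracking. It is subadditive under concatenation and is not increased by orthogonal projections. For any common parametrization, the linear homotopy gives
$$\mathcal A(\gamma,\beta)\le\int|\gamma-\beta|\,(|d\gamma|+|d\beta|). \tag{3.1}$$
Hence arcs with given ends and bounded length form a compact set. The flow will act on classes of arcs at distance zero.

We extend every arc $\gamma:[0,T]\to\mathbb R^d$ to the line by the reflections
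$$\gamma(-u)=2\gamma(0)-\gamma(u),\qquad\gamma(2T-u)=2\gamma(T)-\gamma(u),$$
and call it *smooth* if the extension is $C^\infty$. For smooth $\gamma$ and $\varepsilon>0$, let $S^\varepsilon_t\gamma$ solve
$$\partial_t\gamma=\frac{\gamma_{uu}}{\varepsilon^2+|\gamma_u|^2}.$$
The graph $(\gamma,\varepsilon u)$ in $\mathbb R^{d+1}$ then moves with normal velocity equal to its curvature vector $\kappa$. These graphs are the ramps of [1]; see also [4].

The solution is smooth for all time. Indeed, if $w>0$ is the last component of the unit tangent, then $\partial_tw=w_{ss}+|\kappa|^2w$ and $\partial_t|\kappa|\le|\kappa|_{ss}+|\kappa|^3$. Both functions are periodic, so the maximum principle bounds $1/w$ and $|\kappa|/w$. The reflection symmetries persist, so the ends stay fixed.

**Lemma 4** (cf. [1], [15, §3]). *Let $\zeta_\alpha$, $0\le\alpha\le h$, be a smooth family of smooth arcs with common ends. Let $V$, $\kappa$ and $ds$ be the normal velocity, curvature and arclength of their graphs. Then*
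$$\mathcal A(S^\varepsilon_t\zeta_0,S^\varepsilon_t\zeta_h)\le\int_0^h\!\!\int|V|\,ds\,d\alpha,\qquad \mathcal A(S^\varepsilon_{t+h}\zeta_0,S^\varepsilon_t\zeta_h)\le\int_0^h\!\!\int|V-\kappa|\,ds\,d\alpha.$$

**Proof.** The normal variation $W$ of a family of solutions satisfies $\nabla_tW=\nabla_s^2W+\langle W,\kappa\rangle\kappa$. So $f=(|W|^2+\delta^2)^{1/2}$ satisfies $\partial_tf\le f_{ss}+|\kappa|^2f$, while $\partial_t\,ds=-|\kappa|^2ds$. Integrating over a period and letting $\delta\to0$ shows that $\int|W|\,ds$ is nonincreasing.

Apply this to the homotopies $\alpha\mapsto S^\varepsilon_t\zeta_\alpha$ and $\alpha\mapsto S^\varepsilon_{t+h-\alpha}\zeta_\alpha$. Their variations start from $V$ and $V-\kappa$ respectively. ∎

Parametrize arcs on $[0,1]$, and let $S_t\gamma$ be the limit of $S^\varepsilon_t\gamma$ as $\varepsilon\to0$ along a fixed ultrafilter. Theorem 1 will show that the ordinary limit exists. Homotopies can be smoothed by reflection and mollification, so Lemma 4 gives
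$$\mathcal A(S_t\gamma,S_t\beta)\le\mathcal A(\gamma,\beta). \tag{3.2}$$
Thus $S_t$ extends to all rectifiable arcs, and $S_t\gamma$ has a representative no longer than $\gamma$.

Put $\mathcal D_h(\gamma,\beta)=\sup_{t\ge0}\mathcal A(S_{t+h}\gamma,S_t\beta)$. Then $\mathcal D_0=\mathcal A$ and $\mathcal D_{h+h'}(\gamma,\beta)\le\mathcal D_h(\gamma,\zeta)+\mathcal D_{h'}(\zeta,\beta)$. For a smooth family of immersed arcs, Lemma 4 gives
$$\mathcal D_h(\zeta_0,\zeta_h)\le\int_0^h\!\!\int\Big|\Big(\partial_t\zeta-\frac{\zeta''}{|\zeta'|^2}\Big)^\perp\Big|\,|\zeta'|\,du\,dt. \tag{3.3}$$
In particular, $S_t$ agrees with the classical curve shortening flow as long as the latter exists.

### 3.2 One string is half a unit of time

Let $\phi$ be an even smooth mollifier, rescaled to have support $[-\rho,\rho]$. Let $\Phi\gamma$ be its convolution with the reflected unit speed parametrization of $\gamma$. This is a smooth arc with the same ends, and $\mathcal A(\gamma,\Phi\gamma)\le2\rho\operatorname{len}\gamma$.

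**Lemma 5.** *There is $\rho_0\ge1$ such that, if $\rho\ge\rho_0$, $L=\operatorname{len}x$ and $L'=\operatorname{len}Px=L-D\ge1$, then*
$$\mathcal D_{1/2}(\Phi x,\Phi Px)\le C\Big(\rho^2D+\frac{1+\sqrt{LD}}\rho\Big).$$

**Proof.** Let $x$ have unit speed. Put $\eta=\phi*Y=\Phi Px$ and
$$\psi(u)=1-|\eta'(u)|^2=\tfrac12\iint\phi(u-v)\phi(u-w)|Y'(v)-Y'(w)|^2\,dv\,dw.$$
Norms are taken over $[0,L']$. Lemma 1 gives $\|Y'(\cdot+r)-Y'\|_2\le C(1+|r|)\sqrt D$. Therefore
$$\|\psi\|_1+\|\psi'\|_1+\|\psi''\|_1\le C\rho^2D,\qquad\|\eta'''\|_1+\|\eta''''\|_1\le C\sqrt{LD}/\rho. \tag{3.4}$$

*Step 1: $\Phi x$ is close to $\eta-\frac12\eta''$.* Let $\theta(t)=\min\{s(t)+\min(t,1),L'\}$. This is a nondecreasing $1$-Lipschitz map of $[0,L]$ onto $[0,L']$, which we extend by reflection. We have $|x-Y\circ\theta|\le2$, and the measure $\nu=(1-\dot\theta)\,dt$ gives mass $D$ to $[0,L]$. Put $\tilde x=x\circ\theta^{-1}$, which is defined almost everywhere. For $|r|\le\rho$,
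$$|x(t+r)-\tilde x(\theta(t)+r)|\le6\,\nu[t-2\rho,t+2\rho].$$
Indeed, if this mass is less than $\rho$, it bounds the distance from $\theta^{-1}(\theta(t)+r)$ to $t+r$. Otherwise we use that both points lie within $\rho+2$ of $Y(\theta(t))$. Both $\phi*x$ and $\phi*\tilde x$ have bounded speed, so (3.1) gives
$$\mathcal A(\Phi x,\phi*\tilde x)\le C\rho D.$$

By (2.2), $\tilde x(v)=Y(v-1)+Y'(v-1)$ on $(1,L')$. On this interval $\tilde x-Y=G'$, where
$$G(v)=-\int_0^1rY'(v-r)\,dr.$$
Continue $G$ to the line as a primitive of $\tilde x-Y$. It is bounded, and even about $0$ and $L'$. The formula for $G$ gives $\|G+\frac12Y'\|_1\le C(1+\sqrt{LD})$. Since
$$\phi*\tilde x=\eta-\tfrac12\eta''+\phi'*(G+\tfrac12Y'),$$
we obtain $\mathcal A(\phi*\tilde x,\eta-\frac12\eta'')\le C(1+\sqrt{LD})/\rho$.

*Step 2: $\eta-\frac12\eta''$ flows approximately to $\eta$.* These arcs need not be immersed, so we add two coordinates. Choose $\omega\in[\pi,2\pi]$ with $\omega L'\in\pi\mathbb Z$, and set
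$$f(u)=\psi(u)(\sin\omega u,\sin2\omega u),\qquad\zeta_t=\big(\eta-(\tfrac12-t)\eta'',\,f\big),\quad0\le t\le\tfrac12.$$
These are smooth arcs in $\mathbb R^{d+2}$ with fixed ends.

Where $\psi\le1/2$, the first component has speed at least $1/\sqrt2-C/\rho^2$. Where $\psi\ge1/2$, we have $|f'|\ge c-C/\rho$, because $\cos\omega u$ and $\cos2\omega u$ have no common zero. Thus $c\le|\zeta_t'|\le C$ if $\rho_0$ is large. Also $|\zeta_t'|^2=1-\psi+O(|\eta'''|+|f'|)$, so
$$\Big|\partial_t\zeta-\frac{\zeta''}{|\zeta'|^2}\Big|\le C\big(\psi+|\psi'|+|\psi''|+|\eta'''|+|\eta''''|\big).$$
Adding and removing $f$ costs area at most $C\|\psi\|_1$. Now apply (3.3) and (3.4). ∎

Write $P_r\gamma=rP(\gamma/r)$ for following on a string of length $r$.

**Theorem 1.** *The limit $S_t=\lim_{\varepsilon\to0}S^\varepsilon_t$ exists and is a semigroup. For every rectifiable arc $\gamma$, every $k\ge1$ and $t=kr^2/2$,*
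$$\mathcal A(P_r^k\gamma,S_t\gamma)\le Ck^{-1/6}\big(\sqrt t\,\operatorname{len}\gamma+t\big).$$

**Proof.** First let $r=1$, $L=\operatorname{len}\gamma$ and $\operatorname{len}P^k\gamma\ge1$. Sum Lemma 5 over $k$ steps with $\rho=\rho_0k^{1/6}$. The losses of length add up to at most $L$, so
$$\mathcal D_{k/2}(\gamma,P^k\gamma)\le C\Big(\rho^2L+\frac{k+L\sqrt k}\rho\Big)\le C(Lk^{1/3}+k^{5/6}). \tag{3.5}$$
If $\operatorname{len}P^k\gamma<1$, stop at the first $j$ with $\operatorname{len}P^{j+1}\gamma<1$. Both $P^j\gamma$ and $P^k\gamma$ lie in a ball of radius two. They are therefore within area $CL$ of their chord, which is stationary, and (3.5) still holds.

The bound holds for every ultrafilter, so by scaling it holds for every $r$. Letting $k\to\infty$ with $t$ fixed shows that $S_t\gamma$ does not depend on the ultrafilter. It also gives $\mathcal D_t(\gamma,S_t\gamma)=0$, which is the semigroup property. ∎

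By Theorem 1 and Lemma 3, $S_t\gamma$ has a representative of length at most
$$C\sqrt t\,M(\gamma,\sqrt{2t}). \tag{3.6}$$

### 3.3 Cutting arcs and erasing loops

**Lemma 6.**

*(i) $\mathcal A\big(S_t(\alpha\cdot\beta),\,S_t\alpha\cdot S_t\beta\big)\le\pi t$.*

*(ii) If $\gamma$ is a rectifiable loop staying within distance $r$ of its base point, then*
$$\mathcal A\big(S_t(\alpha\cdot\gamma\cdot\beta),\,S_t(\alpha\cdot\beta)\big)\le5r^2\qquad\text{for }t\ge r^2/2.$$

**Proof.** (i) We may assume that $\alpha,\beta$ are smooth and constant near the junction. The graph of $S^\varepsilon_t\alpha\cdot S^\varepsilon_t\beta$ moves by curvature except at one stationary corner. Mollify in $u$ at scale $\delta$, keeping $\varepsilon$ fixed.

Within $\delta$ of the corner, the velocity is bounded. There the derivative in $u$ traverses the segment between the two one-sided derivatives, up to an error of total variation $O(\delta)$. Hence $\int|V-\kappa|\,ds$ tends to the exterior angle, which is at most $\pi$. Apply Lemma 4, let $\delta\to0$, and then let $\varepsilon\to0$.

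(ii) Put the base point at the origin and first let $\gamma$ be smooth. On the graph of $S^\varepsilon_t\gamma$, the squared norm $f$ satisfies $\partial_tf=f_{ss}-2$ and is at most $\varepsilon^2$ at the ends. By the maximum principle, $f\le\varepsilon^2$ at time $r^2/2$. So $S_{r^2/2}\gamma$ is a point, and by (3.2) the same holds for rectifiable $\gamma$. Apply (i) three times at time $r^2/2$, and then use (3.2). ∎

## 4. The continuous Conga line

### 4.1 The flow of a Brownian path

To compare arcs with different ends, we attach segments joining the corresponding ends, and indicate this by a hat. We say that $\gamma_n\to\gamma$ *in area* if the ends converge and $\mathcal A(\hat\gamma_n,\gamma)\to0$.

Call an arc *thin* if it can be cut into finitely many subarcs whose squared diameters have arbitrarily small sum. A Brownian path $B$ on a compact interval is almost surely thin; compare [7]. Indeed, by Blumenthal's zero-one law, almost every $u$ starts arbitrarily short intervals with $(\operatorname{diam}B[u,u+h])^2\le\delta h$. By Vitali's theorem, finitely many disjoint such intervals cover all but measure $\delta$. A fine dyadic partition of the remainder contributes at most $C\delta$, by the law of large numbers.

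**Lemma 7.** *Let $x$ be thin, with distinct ends, and let $t>0$. There is a class $S_tx$ of rectifiable arcs such that $S_{t_n}x_n\to S_tx$ in area whenever $t_n\to t$ and the rectifiable arcs $x_n$ tend to $x$ in Fréchet distance.*

**Proof.** By (3.6), the classes $S_{t_n}x_n$ have representatives of bounded length. After applying similarities that tend to the identity, and rescaling $t_n$, we may assume that all ends agree.

Cut $x$ into pieces with diameters $r_i$ and $\sum r_i^2<t$. Let $\Pi$ and $\Pi_n$ be the corresponding polygons inscribed in $x$ and $x_n$. Up to backtracking, $x_n$ is $\Pi_n$ with a loop inserted at each vertex. Also $S_t\Pi$ is continuous in $t$, by Lemma 6(i). Hence Lemma 6(ii) gives
$$\limsup_n\mathcal A(S_{t_n}x_n,S_t\Pi)\le5\sum r_i^2.$$
The right side can be made arbitrarily small, so all limit points coincide. ∎

By approximation, Lemma 6(i) and the semigroup property also hold for Brownian arcs.

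### 4.2 From area to length

Let $\mathrm{pr}$ be the projection on the first two coordinates. Call $[u,v]$ an *$r$-trivial* interval of an arc $x$ if:

- $|x(u)-x(v)|\le r$; and
- the loop $\mathrm{pr}\big(x[u,v]\cdot[x(v),x(u)]\big)$ has winding number zero about every point at distance greater than $r$ from it.

Moving $x$ uniformly by $\delta$ turns an $r$-trivial interval into an $(r+2\delta)$-trivial one.

The next lemma combines the grid deformation of Federer and Fleming with the cancellation argument familiar from van Kampen diagrams.

**Lemma 8.** *Let $\gamma$ have unit speed, let $\mathcal A(\gamma,\gamma^*)<a$, and let $0<\eta\le1\le H$. Call a parameter $p$ good if*

*(i) $|\gamma(v)-\gamma(w)|\ge|v-w|/2$ whenever $v,w\in[p-H,p+H]$ and $|v-w|\le\eta$;*

*(ii) every $(1+\sqrt a)$-trivial interval of $\gamma$ containing $p$ has length at most $H$.*

*After removing at most $Ca/\eta^2$ intervals of length $2H$, there is a nondecreasing map $p\mapsto p^*$ on the remaining good parameters such that $|\gamma^*(p^*)-\gamma(p)|\le\eta$.*

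**Proof.** Moving both arcs by at most $\eta/100$, join them by a piecewise linear homotopy of area less than $a$. Take a cubic grid whose cubes have diameter $\eta/20$. By averaging over translations, we can place it in general position so that at most $Ca/\eta^2$ points of the parameter disc map to its skeleton of codimension two.

Apart from these points, the preimages of the grid hyperplanes are disjoint curves, each mapped into a single face. Four curves end at each exceptional point. Thus all but $Ca/\eta^2$ of the hyperplane crossings of $\gamma$ are matched, by disjoint curves, to crossings of the same face by $\gamma$ or $\gamma^*$. Remove the $H$-neighbourhoods of the unmatched crossings.

Call a crossing of $\gamma$ *exposed* if it lies in no closed interval spanned by two crossings of $\gamma$ matched to each other. Count the two ends of $\gamma$ as exposed and matched to the ends of $\gamma^*$. Let a remaining good parameter $p$ lie between consecutive exposed crossings $v$ and $w$.

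Follow $\gamma$ from $v$ to $w$, taking each outermost matching curve as a shortcut. This path stays in one cube, and together with $\gamma[v,w]$ it bounds area less than $a$. A loop bounding area less than $a$ cannot wind around a whole disc of radius $\sqrt a$. So $[v,w]$ is $(1+\sqrt a)$-trivial, and $w-v\le H$. It follows that $v$ and $w$ are matched to $\gamma^*$, and that all crossings between them are matched among themselves.

By (i), two parameters in $[v,w]$ whose images lie in one cube differ by at most $\eta/3$ or by more than $\eta$. We claim that a subinterval whose interior crossings are matched among themselves has length at most $\eta/3$. With no interior crossing, this follows by continuity. Otherwise, the first crossing and its partner split it into three such intervals with fewer crossings. By induction its length is at most $\eta$. Its ends lie in one cube, so its length is at most $\eta/3$.

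Hence $w-v\le\eta/3$, and we take $p^*$ to be the partner of $v$. ∎

### 4.3 The scaling limit

**Theorem 2.** *Couple the walks with a Brownian motion $B$ so that $n^{-1/2}X_0(n\,\cdot)\to B$ uniformly on $[0,1]$ in probability, and put*
$$\Gamma^n_t=n^{-1/2}P^{\lfloor2tn\rfloor}(X_0[0,n]).$$

*(i) For every $t>0$, $\Gamma^n_t\to S_tB$ in area, in probability.*

*(ii) For almost every $t$, the class $S_tB$ almost surely has a unique shortest representative $\Gamma_t$, which is a $C^1$ immersed arc. Moreover, $\Gamma^n_t\to\Gamma_t$ in Fréchet distance and $\operatorname{len}\Gamma^n_t\to\operatorname{len}\Gamma_t$, in probability.*

**Proof.** (i) Put $x=X_0[0,n]$ and $k_0=\lfloor n^{1/4}\rfloor$, and fix $C'$. Applying (3.5) between successive levels $J=k_0,2k_0,4k_0,\dots$ gives
$$\max_{k_0\le k\le C'n}\mathcal A\big(P^kx,S_{(k-k_0)/2}P^{k_0}x\big)\le C\sum_{J\le C'n}(J^{1/3}L_J+J^{5/6}).$$
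By (2.5), the expectation is $O(nk_0^{-1/6}+n^{5/6})=o(n)$. Since $P^{k_0}x$ is within Fréchet distance $k_0=o(\sqrt n)$ of $x$, Lemma 7 applies.

(ii) From any subsequence, extract one along which the convergences just used hold almost surely. Then $\Gamma^n_{t_n}\to S_tB$ whenever $t_n\to t>0$. By Lemma 3, $\operatorname{len}\Gamma^n_t$ is bounded for each $t>0$. So the functions $e_n(t)=\sqrt n\,D_{\lfloor2tn\rfloor}$ have bounded integrals over compact subsets of $(0,\infty)$.

If $e_n(t_n)$ is bounded, Lemma 1 shows that the tangents of $\Gamma^n_{t_n}$ are uniformly $1/2$-Hölder, up to an error $o(1)$. A subsequence then converges, together with its length, to a unit speed $C^1$ arc $\gamma$. Apply Lemma 8 to $\gamma$ with $H>\operatorname{len}\gamma$, small $\eta$, and $a$ so small that nothing is removed. Every arc in the class of $\gamma$ passes, in order, within $\eta$ of all points of $\gamma$. Letting $\eta\to0$ shows that $\gamma$ is the unique shortest representative, up to parametrization. By Fatou's lemma, $S_tB$ has such a representative for almost every $t$.

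Let $\mathcal L(t)$ be the least length in the class $S_tB$. It is nonincreasing. For $t'<t$ we can choose $t_n\in[t',t]$ with $e_n(t_n)$ bounded, so
$$\limsup_n\operatorname{len}\Gamma^n_t\le\mathcal L(t').$$
If $\mathcal L$ is continuous at $t$, the lengths therefore converge to $\mathcal L(t)$, and every Fréchet limit point of $\Gamma^n_t$ is a shortest representative. Fubini's theorem completes the proof. ∎

**Note.** Up to this point we have used only that the steps have finite variance.

## 5. Analyzing length

Theorem 2 concerns $k$ comparable to $n$. For the growth law we need $k$ comparable to $n^{2/3}$, so we must localize it.

### 5.1 Long trivial intervals are rare

**Lemma 9.** *For each $r$, the probability that a given integer time lies in an $r\sqrt k$-trivial interval of $X_0$ longer than $Hk$ tends to zero as $H\to\infty$, uniformly in that time and in $k\ge1$.*

**Proof.** We first fix $0<\delta<1/2$ and prove the following for two-sided Brownian motion:

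$(*)$ Almost surely, no sufficiently long interval $I\ni0$ is $|I|^{1/2-\delta}$-trivial.

Let $T=2^m$, $r_0=T^{1/2-\delta}$ and $h=T^{1/2-\alpha}$, with $\alpha<\delta$ small. Cut $[-T,T]$ into $\lceil T^{3\alpha}\rceil$ equal pieces. Outside an event whose probability is summable in $m$, the first coordinate oscillates by at most $h$ on each piece, and by at least $10h$ on each of $[-T/4,0]$ and $[0,T/4]$.

Suppose that $I\ni0$ is $r_0$-trivial and $T/2\le|I|\le T$. After a possible change of sign, the maximum of the first coordinate on $I$ exceeds both end values by at least $4h$. Call the distance below this maximum the *depth*. Let $I'$ be the union of the pieces contained in $I$. The depth is at least $3h$ on $I\setminus I'$, at the ends of $I'$, and on the closing chord.

Consider the two halves of the path on $I'$, run outwards from the maximum. Say that they have a *gap at scale $\varrho$* if, for some $y$, at all depths in $[2\varrho,4\varrho]$ one half has second coordinate above $y+\varrho$ and the other below $y-\varrho$. A gap with $2r_0\le\varrho\le h/4$ contradicts triviality. Indeed, the point with depth $3\varrho$ and second coordinate $y$ is then at distance at least $\varrho$ from the loop and has winding number $\pm1$.

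For fixed $I'$, given the time of the maximum, the two depths are independent Brownian meanders [5]. A meander of duration $l$ has density $\sqrt{\pi l/2}$ divided by its final value, with respect to a three-dimensional Bessel process [8]. At the cost of a factor $CT^{2\alpha}$, we may therefore replace the depths by independent Bessel processes run forever. The second coordinates are independent Brownian motions.

Perform a trial at scale $\varrho$ as follows. Stop each half when it first reaches depth $\varrho$, and call the one with the larger second coordinate upper. The trial succeeds if, at all later times spent at depths in $[2\varrho,4\varrho]$, the second coordinate of the upper half has increased by more than $\varrho$ and that of the other has decreased by more than $\varrho$. Success gives a gap. By scaling, it has a fixed positive conditional probability.

Let $J\ge1$ be the least integer such that a failure has been seen by the time each half first reaches depth $8^J\varrho$. Then $\mathbb P(j<J<\infty)\le8^{1-j}$, because a later failure requires a return to depth $4\varrho$. After a failure, start a new trial at scale $8^J\varrho$. By the strong Markov property the trials are i.i.d., so the sum of the $J$'s before the first success has an exponential moment.

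Thus the probability of no gap between scales $2r_0$ and $h/4$ is at most $C(h/r_0)^{-c}$. Summing over the $O(T^{6\alpha})$ choices of $I'$ gives $CT^{8\alpha-c(\delta-\alpha)}$. This is summable in $m$ for small $\alpha$, which proves $(*)$.

By Einmahl's theorem [6], a walk with a finite moment of order $p\in(2,3]$ can be coupled with Brownian motion with almost sure error $o(t^{1/p})$. Extend our walk in both directions from the given time. The error is then at most $\xi+|t|^{1/p}$, where $\xi$ is finite and its law does not depend on that time. After diffusive rescaling, an $r\sqrt k$-trivial interval of length $Tk$ becomes an $(r+2\xi+2T^{1/p})$-trivial Brownian interval of length $T$. Apply $(*)$ with $1/2-\delta>1/p$. ∎

From now on $X_j=P^j(X_0[0,n])$. Interpolating linearly in $j$ gives a continuous map $X(j,t)$ on the strip $[0,k]\times[0,\infty)$.

An *$R$-descent* from a point of the strip is a path in the strip to a point $(0,u)$, $u\le n$, along which $X$ stays within $R\sqrt k$ of its initial value. We call $u$ an *$R$-ancestor* of the point.

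The backward chain defines a path that moves from $(j,U_j)$ to $(j,U_{j-1})$ and then to $(j-1,U_{j-1})$. By Lemma 2 and Doob's inequality, it is an $R$-descent with $\mathbf P$-probability at least $1-C/R^2$. From a noninteger level, we first move down to an integer one. Fix $R_0\ge1$ with $C/R_0^2\le1/4$. Then every point has an $R_0$-descent.

**Lemma 10.**

*(i) If $(0,u)$ and $(0,u')$ are joined in the strip by a path whose image has diameter at most $r$, then $[u,u']$ is $(r+R_0\sqrt k)$-trivial for $X_0$.*

*(ii) If $[t,t']$ is $r$-trivial for $X_k$, and $u\le u'$ are $R_0$-ancestors of $(k,t)$ and $(k,t')$, then $[u,u']$ is $(2r+CR_0\sqrt k)$-trivial for $X_0$.*

**Proof.** Consider any closed path in the strip, and a point $q$ at distance greater than $R_0\sqrt k$ from its image under $\mathrm{pr}\circ X$. An $R_0$-descent from a preimage of $q$ reaches the boundary of the strip without meeting the path. So the path has winding number zero about every preimage of $q$. It is therefore null-homologous in their complement, and its image has winding number zero about $q$. Closing the given path along level zero proves (i).

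For (ii), an $R_0$-descent from $(k,t'')$ with $t\le t''\le t'$ either ends in $[u,u']$ or meets one of the two given descents. Hence $X_k[t,t']$ lies within $3R_0\sqrt k$ of $X_0[u,u']$. A point at distance greater than $2r+CR_0\sqrt k$ from the projected loop of $X_0[u,u']$ is thus at distance greater than $r$ from that of $X_k[t,t']$. By the first paragraph, the two loops have the same winding number about it. ∎

Now let $k\to\infty$ and $I=\lfloor n/k\rfloor\to\infty$. Divide $[0,n]$ into *blocks* $[u_i,u_{i+1}]$, where $u_i=ik$ for $i<I$ and $u_I=n$.

A block is *firm* if it meets no $r\sqrt k$-trivial interval of $X_0[0,n]$ longer than $Hk$. In each argument, $r$ is the constant required by Lemma 10, and the integer $H$ is chosen afterwards. By Lemma 9, each block is then firm with probability as close to one as we wish.

For $0<i<I$, let $\tau_i$ be the first time at which $\mu_{k,t}[0,u_i]=1/2$. Put $\tau_0=0$, $\tau_I=n+k$ and
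$$\ell_i=s_k(\tau_i)/\sqrt k.$$
Indices outside $[0,I]$ are replaced by the nearest endpoint. The point $(k,\tau_i)$ has $R_0$-ancestors on both sides of $u_i$. So Lemma 10(i) gives, for $i'\le I$,
$$\text{block }i\text{ is firm and }\ell_{i'}\le\ell_i+1\quad\Longrightarrow\quad i'\le i+H. \tag{5.1}$$

**Lemma 11.** *For every $\varepsilon>0$ there is $\delta>0$ such that, with probability at least $1-\varepsilon$, every set $\mathcal I$ of at most $\delta I$ indices satisfies $\sum_{i\in\mathcal I}(\ell_{i+1}-\ell_i)\le\varepsilon I$.*

**Proof.** Cut block $i$ into $m_i$ cells as in Lemma 3, with $\mathbb Em_i^2\le C$ by (2.4). For each boundary $w$ between cells, let $F_w(t)$ be the $\mu_{k,t}$-mass of the cells after $w$. This is a continuous distribution function, and $ds_k\le C\sqrt k\sum_wdF_w$.

All but mass $2\beta$ of $dF_w$ is carried by times at which $\beta\le F_w\le1-\beta$. Choose $R\ge R_0$ with $C/R^2<\beta$. At such a time $t$, the point $(k,t)$ has $R$-ancestors on both sides of $w$. If $w$ lies in a firm block $i$, Lemma 10(i) places all its $R$-ancestors within $Hk$ of $w$. Hence $\tau_{i-H-1}\le t\le\tau_{i+H+2}$. It follows that
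$$\sum_{i\in\mathcal I}(\ell_{i+1}-\ell_i)\le C\beta\sum_im_i+C\sum\nolimits'm_i,$$
where the last sum is over blocks that are not firm or lie within $H+3$ of $\mathcal I$. Use Cauchy–Schwarz, and choose $\beta$, $H$ and $\delta$ in this order. ∎

### 5.2 A typical stretch of a particle path

Let $\iota$ be uniform on $\{0,\dots,I-1\}$ and independent of the walk. Put
$$W(v)=\frac{X_0((\iota+v)k)-X_0(\iota k)}{\sqrt k},\qquad\Gamma^{(N)}=\frac{X_k[\tau_\iota,\tau_{\iota+N}]-X_0(\iota k)}{\sqrt k}.$$
Use any coupling in which $W$ converges locally uniformly in probability to a two-sided Brownian motion $B$. The essential feature of the next lemma is that $a$ does not depend on $N$.

**Lemma 12.** *For every $\varepsilon>0$ there is $a$ such that, for each sufficiently large $N$, the following holds with probability at least $1-\varepsilon-o(1)$. The ends of $\Gamma^{(N)}$ are within $a$ of $B(0)$ and $B(N)$, and*
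$$\mathcal A\big(\hat\Gamma^{(N)},S_{1/2}B[0,N]\big)<a.$$

**Proof.** *Step 1: descents that move slowly.* Given $v\in[0,L_k]$, set
$$t_k=s_k^{-1}(v),\qquad t_{j-1}=s_j^{-1}(s_j(t_j)-1).$$
Let $Y_j$ be the unit speed parametrization of $X_j$, and $z_j=X_{j-1}-X_j$. For $j<k$ we have $t_j\le n+j$, and $|z_{j+1}(t_j)|=1$ if $t_j>0$. For $1\le j<k$ put
$$\delta_j=\sup\{|Y_j'(w)-z_{j+1}(t_j)|:\ w>0,\ s_j(t_j)-1\le w\le s_j(t_j)\},$$
with $\delta_j=0$ if $t_j=0$. By (2.2), $|X_j(t_j)-X_{j-1}(t_{j-1})|\le2\delta_j$ when $t_{j-1}>0$. Thus these times define a $CR$-descent whenever
$$\sum_j\delta_j\le R\sqrt k. \tag{5.2}$$

Since $ds_{j+1}\le ds_j$ on $[0,n+j]$, induction shows that the image of $dv$ under $v\mapsto t_j$ is at most $ds_{j+1}$ on $(0,n+j]$. The two parts of Lemma 1 then give $\int\delta_j^2\,dv\le C(D_j+D_{j+1})$. Apply Cauchy–Schwarz, group the levels dyadically and use (2.5):
$$\mathbb E\int\sum_j\delta_j\,dv\le C\sum_{J=2^m\le k}\big(J\,\mathbb EL_k\,\mathbb EL_{J-1}\big)^{1/2}\le Cn.$$
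So (5.2) fails on a set of expected measure at most $CI\sqrt k/R$.

By (5.1), the intervals $\sqrt k\,[\ell_i,\ell_i+1]$, for firm blocks $i<I-H$, lie in $[0,L_k]$ and overlap at most $H+1$ times. For large $R$, the intervals for $\iota$ and $\iota+N$ therefore both contain points satisfying (5.2), with probability close to one. Call the resulting sequences $t_j$ and $t_j'$.

After enlarging $H$, Lemmas 9 and 10(i) show that, again with probability close to one,
$$|t_0-\iota k|\le Hk,\qquad|t_0'-(\iota+N)k|\le Hk. \tag{5.3}$$
Neither $R$ nor $H$ depends on $N$. We work on this event, with $N>2H$ and $\iota>H$.

*Step 2: the evolution between the two descents.* For $j<k$ define
$$\gamma_j=[X_{j+1}(t_j),X_j(t_j)]\cdot X_j[t_j,t_j'].$$
By uniqueness of the follower,
$$P\gamma_{j-1}=X_j[t_{j-1},t'_{j-1}]\cdot[X_j(t'_{j-1}),X_{j-1}(t'_{j-1})].$$
Hence $\gamma_j$ and $P\gamma_{j-1}$ have equal length, at least one. They agree except on the first and last unit of length, where they differ by at most $C(\delta_j+\delta'_j)$.

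Let $k_0=\lfloor k^{1/4}\rfloor$. In this step, hats attach segments to the ends of $\gamma_{k_0}$. These segments have length at most $CR\sqrt k$. For $\rho\le\sqrt k$, Lemma 6(i) and (3.1) give
$$\mathcal A\big(S_{1/2}\widehat{\Phi\gamma_{j-1}},\widehat{\Phi\gamma_j}\big)\le\pi+\mathcal D_{1/2}(\Phi\gamma_{j-1},\Phi P\gamma_{j-1})+CR\sqrt k(\delta_j+\delta_j').$$
Sum as in (3.5) between the levels $J=k_0,2k_0,\dots$, using $\rho=\rho_0J^{1/6}$ and (5.2). This yields
$$\mathcal A\big(S_{(k-1-k_0)/2}\gamma_{k_0},\hat\gamma_{k-1}\big)\le CR^2k+C\sum_{J<k}J^{1/3}\operatorname{len}\gamma_J. \tag{5.4}$$

The time $t_0$ is a nondecreasing function of $t_J$. So, by (5.3), the intervals $[t_J,t'_J]$ obtained for different $\iota$ overlap at most $N+2H+1$ times. On our event, the expectation of $\operatorname{len}\gamma_J$ is therefore at most $CNk/\sqrt J$. For fixed $N$, the sum in (5.4) is $o_P(k)$.

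Also, $P\gamma_{k-1}$ is within area $o_P(k)$ of $\gamma_{k-1}$. It differs from $X_k[\tau_\iota,\tau_{\iota+N}]$ only by end pieces of length $O(\sqrt k)$.

*Step 3: the initial arc.* The arc $\gamma_{k_0}$ is within Fréchet distance $Ck_0$ of $X_0[t_0,t_0']$. After centring and rescaling it has the form $\alpha\cdot\beta\cdot\alpha'$, where $\beta\to B[H,N-H]$. The arcs $\alpha,\alpha'$ are within $o(1)$ of subarcs of $B[-H,H]$ and $B[N-H,N+H]$.

By Lemma 6(i), we may flow the three pieces separately at a cost of at most $\pi$. The middle one gives $S_{1/2}B[H,N-H]$ in the limit, by Lemma 7. By (3.6), the outer ones give arcs whose lengths are tight, uniformly in $N$. The same decomposition applies to $S_{1/2}B[0,N]$. End pieces of tight length contribute tight area. Together with (5.4), divided by $k$, this proves the lemma. ∎

### 5.3 The law of large numbers

Call a sequence of levels $k=k(n)$ *regular* if $\mathbb ED_k=O(nk^{-3/2})$. Given $k\to\infty$ with $k=o(n)$ and $\varepsilon\in(0,1)$, the bound (2.5) provides regular sequences in both $[(1-\varepsilon)k,k]$ and $[k,(1+\varepsilon)k]$.

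**Theorem 3.** *There is $\lambda_d\in(0,\infty)$, depending only on $d$, such that*
$$\sqrt k\,L_k/n\to\lambda_d\quad\text{in probability as }k\to\infty,\ n/k\to\infty.$$
*Along regular sequences, $\max_i|\ell_i-\lambda_di|=o_P(I)$. The least length $\mathcal L(t)$ in the class $S_tB[0,1]$ satisfies $\sqrt{2t}\,\mathcal L(t)\to\lambda_d$ in probability as $t\to0$.*

**Proof.** Let the levels be regular.

*Step 1: bounded area cannot shorten a long stretch by much.* Fix $a,\delta>0$. We claim that
$$\lim_{N\to\infty}\limsup_k\ \mathbb P\big(\exists\gamma^*:\ \mathcal A(\Gamma^{(N)},\gamma^*)<a,\ \operatorname{len}\gamma^*<\operatorname{len}\Gamma^{(N)}-\delta N\big)=0. \tag{5.5}$$
We check the hypotheses of Lemma 8 for the unit speed parametrization of $X_k/\sqrt k$. Its total length is $\ell_I=O_P(I)$.

Let $p\in[\ell_i,\ell_{i+1}]$, where block $i$ is firm with constant $H_1$. By Lemma 10(ii), every $(1+\sqrt a)$-trivial interval containing $p$ lies in $[\ell_{i-H_1-1},\ell_{i+H_1+2}]$. For large $H$, this interval is shorter than $H$ for all but a small fraction of the indices $i$. By Lemma 11, hypothesis (ii) thus holds outside a set of measure $\varepsilon I$, with probability at least $1-\varepsilon$.

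For the measure $\mathfrak m$ of Lemma 1, $\sqrt k\,\mathfrak m$ has mass at most $\sqrt kD_k=O_P(I)$. With probability at least $1-\varepsilon$, outside another set of measure $\varepsilon I$, its mass within rescaled distance $H$ of $p$ is at most a constant $C'$. Near such a point, tangents at distance $h$ differ by at most $2\sqrt{C'(h+k^{-1/2})}$. So for small $\eta$ and large $k$, hypothesis (i) holds, and the chord from $p$ to $p+\eta/\varepsilon$ has length at least $(1-\varepsilon)\eta/\varepsilon$.

With probability $1-O(\sqrt\varepsilon)$, the two exceptional sets occupy length at most $\sqrt\varepsilon N$ in $\Gamma^{(N)}$. Apply Lemma 8 along an arithmetic progression of step $\eta/\varepsilon$, and average over its starting point. This gives
$$\operatorname{len}\gamma^*\ge(1-3\varepsilon)\operatorname{len}\Gamma^{(N)}-2\sqrt\varepsilon N-C'',$$
with $C''$ independent of $N$. Since $\mathbb E\operatorname{len}\Gamma^{(N)}\le CN$, we obtain (5.5).

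*Step 2: identifying the constant.* Along a subsequence, $\big(W,(\ell_{\iota+m}-\ell_\iota)_{m\in\mathbb Z}\big)$ converges in law to a pair $(B,\ell^*)$ with jointly stationary increments. Realize the convergence almost surely. By (2.5), $\mathbb E\ell^*_1<\infty$, and by (5.1), $\mathbb E\ell^*_1>0$. By the ergodic theorem, $\ell^*_N/N$ converges to a shift-invariant variable $\xi$ with this mean.

Let $F_a(N)$ be the infimum of the lengths of arcs at area distance less than $a$ from $S_{1/2}B[0,N]$. On the event of Lemma 12,
$$F_a(N)\le\operatorname{len}\Gamma^{(N)}+2a.$$
On that event every competitor, with two segments attached, is within area $2a$ of $\Gamma^{(N)}$. Thus (5.5) gives
$$\lim_{a\to\infty}\limsup_{N\to\infty}\ \mathbb P\big(|F_a(N)/N-\xi|>\delta\big)=0\qquad\text{for every }\delta>0. \tag{5.6}$$
So $\xi$ is a function of $B$. Brownian increments are ergodic, so $\xi$ is a constant $\lambda_d\in(0,\infty)$. By (5.6), it depends neither on the subsequence nor on the step law.

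*Step 3: summation.* For large $N$, with probability close to one, all but an arbitrarily small fraction of the indices $i$ satisfy $|\ell_{i+N}-\ell_i-\lambda_dN|\le\delta N$. Choose a residue class modulo $N$ in which the exceptional fraction is equally small. By Lemma 11, its exceptional stretches contribute little length. Summing gives $\max_i|\ell_i-\lambda_di|=o_P(I)$.

Taking $i=I$ proves the first assertion for regular sequences. Monotonicity of $L_k$ extends it to all sequences. Now take $k=\lfloor2tn\rfloor$ and apply Theorem 2(ii). This gives the last assertion along a set of times of full measure, and monotonicity of $\mathcal L$ gives it in general. ∎

## 6. Freezing in the tail

Let $\sigma_k(t)$ be the largest median of $\mu_{k,t}$. It records which part of the leader's path particle $k$ is tracing at time $t$.

**Lemma 13.**

*(i) If $K=o(n)$ and $\varepsilon>0$, then with probability tending to one,*
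$$\mu_{k,t}\{u:|u-\sigma_k(t)|>\varepsilon n\}\le\varepsilon\qquad\text{for all }k\le K\text{ and all }t.$$

*(ii) $n-\sigma_k(n)=O_P(k^{3/2})$, uniformly in $k$ and $n$.*

**Proof.** (i) Work in the strip of height $K$, and take $R\ge R_0$ with $C/R^2\le\varepsilon$. There are $R$-ancestors on both sides of the median. Any two $R$-ancestors of one point span a $CR\sqrt K$-trivial interval. By Lemma 9, applied at $O(1/\varepsilon)$ fixed times, with probability tending to one no such interval is longer than $\varepsilon n$.

(ii) Choose $\lceil\sqrt k\rceil+1$ equally spaced points on the segment from $(k,n)$ to $(0,n)$, and an $R_0$-ancestor of each. We may take the first ancestor to be at most $\sigma_k(n)$ and the last to be $n$. Strings have length at most one, so consecutive ancestors span $C\sqrt k$-trivial intervals.

These intervals cover $[\sigma_k(n),n]$, and each meets at most $H+2$ firm blocks. For large $H$, any given collection of blocks is at least half firm with probability close to one. Apply this to the last $\lceil CH\sqrt k\rceil$ blocks. If there are fewer blocks than this, the bound is immediate. ∎

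**Theorem 4.** *As $n\to\infty$, the following hold in probability.*

*(i) $K_n/n^{2/3}\to(3\lambda_d/2)^{2/3}$.*

*(ii) $\displaystyle n^{-1/2}\sup_{k\ge0}\Big|X_k(n)-X_0\Big(\big(n-\tfrac2{3\lambda_d}k^{3/2}\big)_+\Big)\Big|\to0$.*

*(iii) For every sequence $k\to\infty$, $\displaystyle\ \frac{\sqrt k\,s_k(n)}n-\Big(\lambda_d-\frac{2k^{3/2}}{3n}\Big)_+\to0$.*

**Proof.** Reeling in the line changes nothing before time $n$, so we keep the setting of Section 5. Write $\lambda=\lambda_d$. If $\sigma_k(t)$ lies in block $i$, then $\tau_{i-1}\le t\le\tau_{i+2}$. So Theorem 3 gives, along regular sequences,
$$\sup_{t\le n+k}\big|\sqrt k\,s_k(t)-\lambda\sigma_k(t)\big|=o_P(n). \tag{6.1}$$

Let $k$ and $k'=k+m$ be regular, with $k$ and $m$ of order $n^{2/3}$. We claim that
$$\sigma_k(n)-\frac{m\sqrt{k'}}\lambda-o_P(n)\ \le\ \sigma_{k'}(n)\ \le\ \Big(\sigma_k(n)-\frac{m\sqrt k}\lambda\Big)_++o_P(n). \tag{6.2}$$

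For the upper bound, run the backward chain from $(k',n)$ to level $k$. Since $ds_j\le ds_k$ on $[0,n]$ for $j\ge k$, Lemma 2 gives
$$s_k(U_k)\le\Big(s_k(n)-\sum_{j=k+1}^{k'}E_j\Big)_+.$$
The sum is $m+o(m)$ in probability, and $\mu_{k',n}=\mathbf E\,\mu_{k,U_k}$. Now use (6.1) and Lemma 13(i).

For the lower bound, choose $t'$ with $s_{k'}(t')=s_{k'}(n)+m+m^{2/3}$. If there is no such time, the bound follows directly from (6.1), Theorem 3 and $\sigma_k(n)\le n$. Otherwise run the chain from $(k',t')$ to level $k$. Since $ds_{k'}\le ds_j$ on $[0,n+j]$, either the chain is absorbed at the right endpoint or
$$s_{k'}(t')-s_{k'}(U_k)\le\sum_{j=k+1}^{k'}E_j.$$
Thus $U_k\ge n$ with $\mathbf P$-probability tending to one. Lemma 13(i) gives $\sigma_{k'}(t')\ge\sigma_k(n)-o_P(n)$, and (6.1) completes the proof of (6.2).

Apply (6.2) along finitely many regular levels $k_i\in[i\varepsilon n^{2/3},(i+\frac12)\varepsilon n^{2/3}]$, $i\ge1$. By Lemma 13(ii), $\sigma_{k_1}(n)=n-O_P(\varepsilon^{3/2}n)$. The sums of the increments are Riemann sums for $\lambda^{-1}\int\sqrt k\,dk$. Letting $\varepsilon\to0$ and using monotonicity in $k$, we obtain
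$$\sup_k\Big|\sigma_k(n)-\Big(n-\frac2{3\lambda}k^{3/2}\Big)_+\Big|=o_P(n). \tag{6.3}$$
Together with (6.1) and the monotonicity of $s_k(n)$ in $k$, this proves (iii) when $k=O(n^{2/3})$.

Let $k_*=\lfloor(3\lambda n/2)^{2/3}\rfloor$. By what we have just proved, particle $\lfloor(1-\varepsilon)k_*\rfloor$ has moved with probability tending to one, while $s_{k_*}(n)=o_P(k_*)$. A particle must travel a unit distance before its follower starts, so $s_{k+1}(n)\le(s_k(n)-1)_+$. Hence $K_n\le k_*+o_P(k_*)$. This proves (i), and also (iii) for the remaining $k$.

Finally, for $k\le2k_*$, the position $X_k(n)$ is within $R_0\sqrt{2k_*}$ of the leader's position at an ancestor time. The proof of Lemma 13(i) shows that this time is $\sigma_k(n)+o_P(n)$, uniformly in $k$. Now (6.3) and tightness in Donsker's theorem give (ii) for these $k$. For larger $k$, both positions in (ii) are zero with probability tending to one. ∎

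## Conclusion

The inextensible Conga line is governed by curve shortening flow, and the single constant $\lambda_d$ determines its speed, its extent and its shape. We have not computed this constant. We have also not classified the singularities of the limiting flow, which would give an analogue of the cusp theorem in [2]. We expect the same limit for elastic strings of positive rest length, but our proofs cover only inextensible ones.
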